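\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cP}{{\cal P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1} {\it #2}\\[1mm]}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}\ }

\title{Sharp screening for classical charges:\\ Charge transfer, binding energy and Korevaar's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Capet and Friesecke proved that classical electrons attracted by hard-core nuclei of total charge $Z\to\infty$ screen each nucleus to leading order. We find the first correction, for arbitrary nuclear charges. The net charges of the atoms are of order $\sqrt Z$, their interaction energy is of order $Z$, and the largest negative ion has an excess of order $\sqrt Z$ electrons. In each case we determine the coefficient. The proof rests on a new estimate for the chemical potential of charges on a sphere. It also yields Korevaar's conjectured discrepancy bound for Fekete points on spheres of every dimension $m\ge2$.
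\end{abstract}

\section{Introduction}
This paper asks how accurately the electrons of a molecule cancel the fields of its nuclei. We use the classical model of Capet and Friesecke [CF09]. Nuclei of charges $Z_1,\dots,Z_M>0$, with sum $Z$, sit at points $R_\alpha\in\R^3$. They are surrounded by disjoint closed hard cores of radius $d$. One minimizes
\[
 V_N(x_1,\dots,x_N)=-\sum_{i,\alpha}\frac{Z_\alpha}{|x_i-R_\alpha|}+\sum_{i<j}\frac1{|x_i-x_j|}
 \quad\mbox{subject to } |x_i-R_\alpha|\ge d .
\]
Let $E(N)$ be the infimum, $S_\alpha=\{|x-R_\alpha|=d\}$ and $\Sigma=\bigcup S_\alpha$. By [CF09, Proposition 1.1], minimizers exist for $N\le Z+1$, and all electrons of a minimizer lie on $\Sigma$. We write $N_\alpha$ for the number on $S_\alpha$, and $N_*$ for the largest $N$ for which a minimizer exists.

The main theorem of [CF09] says that for $N=Z\to\infty$ the net charge of each atom is $o(Z)$, its electrons equidistribute, and the interaction between the atoms is $o(Z^2)$. It is also shown there that $N_*=Z+o(Z)$. Our main results are
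\begin{itemize}
\item the true orders of these quantities, with exact coefficients for the charges, the interaction and $N_*$ (Theorems \ref{t1} and \ref{t2});
\item equidistribution at the scale of the particle spacing for minimizers on a sphere of any dimension (Theorem \ref{t3}).
\end{itemize}

We need some notation. Let $K(x)=1/|x|$. For signed measures put
\[
 U^\nu=K*\nu,\quad \langle\nu,\nu'\rangle=\int U^\nu d\nu',\quad \|\nu\|^2=\langle\nu,\nu\rangle,\quad
 W(\nu)=\frac12\iint_{x\ne y}K(x-y)\,d\nu\,d\nu .
\]
For positive measures of equal mass, $d_\infty$ is the least $D$ such that one can be transported to the other with no mass moving further than $D$. Let $\sigma_\alpha$ be the uniform probability measure on $S_\alpha$, $\rho_\alpha=Z_\alpha\sigma_\alpha$ and $\rho=\sum\rho_\alpha$.

One constant enters. The least Coulomb energy of $n$ points on the unit sphere is $\frac12n^2-\frac23\kappa n^{3/2}+o(n^{3/2})$ for some $\kappa>0$ (Theorem \ref{t3}c and Appendix B). The universal optimality of the triangular lattice [Op26a] gives
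\begin{equation}\label{kappa}
 \kappa=-\frac{3\,\zeta_\triangle(1)}{8\sqrt\pi}=0.8295\dots,
\end{equation}
where $\zeta_\triangle(z)$ is the analytic continuation of $\sum_{a\neq0}|a|^{-z}$ over the triangular lattice of density one. Nothing else in the paper depends on [Op26a].

The correction to screening is governed by the functional
\begin{equation}\label{I}
 I(\nu)=\frac12\|\nu\|^2-\sum_\alpha\chi_\alpha\,\nu(S_\alpha),\qquad \chi_\alpha=\frac\kappa d\sqrt{Z_\alpha/Z}.
\end{equation}
It is defined on the set $\cK$ of signed measures $\nu$ on $\Sigma$ such that $\nu+\rho/\sqrt Z$ is nonnegative and has finite energy. Let $\nu_t$ be its minimizer among measures of mass $t$, and let $t_*$ be the mass of its minimizer on all of $\cK$. When all $Z_\alpha$ exceed a fixed multiple of $\sqrt Z$, these objects are given explicitly by the capacitance matrix of the cores (Proposition \ref{limit}d).

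Put $\delta=1/64$ and $V^{nuc}=\sum_{\alpha<\beta}Z_\alpha Z_\beta/|R_\alpha-R_\beta|$. Let $E^{at}_\alpha$ be the minimal energy of $\lfloor Z_\alpha\rfloor$ electrons when only the nucleus $\alpha$ is present.

\begin{theorem}\label{t1} Fix $t_0>0$. Let $Z_1,\dots,Z_M>0$ be arbitrary with $Z$ large, and let $N=Z+t\sqrt Z$ with $|t|\le t_0$. Let $\mu=\sum\delta_{x_i}$ be the counting measure of a minimizer of $V_N$, and $\mu_\alpha=\mu|_{S_\alpha}$. Then, with constants depending only on $t_0$ and the cores:\\[1mm]
a) (Charge transfer) For all $f\in C^3(\Sigma)$,
\[
 \int f\,d\mu=\int f\,d\rho+\sqrt Z\int f\,d\nu_t+O\bigl(\|f\|_{C^3}Z^{1/2-\delta}\bigr).
\]
In particular $N_\alpha=Z_\alpha+\nu_t(S_\alpha)\sqrt Z+O(Z^{1/2-\delta})$.\\[1mm]
b) (Equidistribution) If $N_\alpha\geq1$, then $d_\infty(\mu_\alpha,N_\alpha\sigma_\alpha)\le C\sqrt Z/N_\alpha$. For every $\alpha$ and every spherical cap $\Omega\subseteq S_\alpha$,
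\[
 |\mu(\Omega)-Z_\alpha\sigma_\alpha(\Omega)|\le C\sqrt Z .
\]
c) (Interaction energy)
\[
 E(N)+V^{nuc}-\sum_\alpha E^{at}_\alpha=Z\,I(\nu_t)+O(Z^{1-2\delta}).
\]
\end{theorem}

\begin{theorem}\label{t2} (Largest negative ion) $N_*=Z+t_*\sqrt Z+O(Z^{1/2-\delta})$, where $c\le t_*\le C$ for positive constants depending only on the cores. For a single atom, $t_*=\kappa$.
\end{theorem}

The numbers $\chi_\alpha$ act as electronegativities. Take $N=Z$ and $Z_\alpha/Z\to z_\alpha>0$, with the $z_\alpha$ not all equal. Testing $I$ with a small multiple of $\sigma_\alpha-\sigma_\beta$ gives $I(\nu_0)\le-c$. Thus some atom has net charge of exact order $\sqrt Z$, and the molecule has an ionic binding energy of exact order $Z$. The orders in Theorem \ref{t1} are therefore optimal. We also see that $N_\alpha/Z_\alpha\to1$ whenever $Z_\alpha\gg\sqrt Z$. The same test shows that this fails for $M=2$, $Z_2=\sqrt Z$.

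Both theorems follow from a result on one sphere, which we prove in all dimensions. Let $m\geq2$, $s=m-1$ and $K(x)=|x|^{-s}$ on $\R^{m+1}$. Let $\sigma$ be the uniform probability measure on the unit sphere $\Sp^m$. For a function $\tau$ of mean zero, identified with the measure $\tau\sigma$, put
\[
 F_\tau(n)=\min\Bigl\{W(\mu-n\sigma-\tau)\ :\ \mu=\sum_{i=1}^n\delta_{x_i},\ x_i\in\Sp^m\mbox{ distinct}\Bigr\}.
\]
This describes $n$ charges in the external potential $-U^\tau$. For $\tau=0$ the minimizers are the Fekete points, and their energy is $\frac12n^2+F_0(n)$.

\begin{theorem}\label{t3} (One sphere) Let $\vartheta=1+s/m$ and $\eta=1/(5m)$. Suppose $A\ge1$, $\|\tau\|_{C^3}\le An^{s/m}$, and $\mu$ is a minimizer for $F_\tau(n)$. Then, with all constants depending only on $m$:\\[1mm]
a) (Transport) $d_\infty(\mu,n\sigma)\le CA\,n^{-1/m}$.\\[1mm]
b) (Linear response) If $A\le c_1n^{1/m}$, then
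\[
 \Bigl|\int f\,d(\mu-n\sigma-\tau)\Bigr|\le C\|f\|_{C^3}\,n^{s/m}\min\{1,A^{m+1}n^{-\eta}\}.
\]
c) (Chemical potential) There is a constant $e_m$ with $F_0(n)=e_mn^\vartheta+O(n^{\vartheta-\eta})$, and for $n\le n'\le2n$,
\[
 F_0(n')-F_0(n)=e_m(n'^\vartheta-n^\vartheta)+O\bigl((n'-n+\sqrt n)\,n^{s/m-\eta}\bigr).
\]
\end{theorem}
We define $\kappa=-\frac32e_2$. The point of c) is that the expansion can be differentiated. The expansion alone is far too coarse for Theorem \ref{t1}, since its error is much larger than $Z$.

By a), $|\mu(\Omega)-n\sigma(\Omega)|$ is at most $n$ times the measure of the $CAn^{-1/m}$-neighbourhood of $\partial\Omega$. Hence
\begin{equation}\label{kor}
 \sup_{\Omega\ {\rm cap}}\Bigl|\frac{\mu(\Omega)}n-\sigma(\Omega)\Bigr|\le Cn^{-1/m}\qquad\mbox{for Fekete points on }\Sp^m .
\end{equation}
No set of $n$ points has $d_\infty(\mu,n\sigma)$ of smaller order than $n^{-1/m}$.

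We now compare with earlier work. The bound (\ref{kor}) was conjectured by Korevaar [Ko96]. The best previous bound we know is G\"otz's $O(n^{-1/m}\log n)$ [Go00]; see [MM19] for the history. Our a priori estimates are of the type found in [Da78, KM98, Go00], and on their own they give G\"otz's logarithm. The law $N_*-Z\approx0.83\sqrt Z$ for one sphere is known heuristically in colloid physics as charge inversion [Sh99]. The ionic bond between two unlike spheres was found by simulation and Wigner crystal arguments in [MHK00]. We know of no earlier proofs. The quantum model behaves differently: by [Op26b] it binds at most $Z+CM$ electrons.

The $n^{3/2}$ term on $\Sp^2$ was conjectured in [KS98]. For next-order terms of Riesz energies see [PS17] and the recent preprint [BGHM26], and for the link with universal optimality see [PS20]. We claim no novelty for the first assertion of Theorem \ref{t3}c. Equidistribution of energy by cutting and pasting goes back to [RS15]. It was extended to Riesz kernels in [PR18] under an additional decay hypothesis, and local laws at positive temperature are proved in [PS25]. Transporting particles together with their background is a device of [LS18]. The passage from bounded vector fields to bounded transport is as in [Mo65, ST10].

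The new step is to open a mesoscopic hole by such a transport and refill it with a different number of particles. This shows that the averaged potential tends to a constant at a power rate. The errors are polynomial in $D=n^{1/m}d_\infty(\mu,n\sigma)$, which leads to $D\le C(A+\log D)$ and removes the logarithm.

The exponents $\delta$ and $\eta$ are not optimized. For neutral molecules with equal nuclear charges we have $\nu_0=0$, so there Theorem \ref{t1} gives only upper bounds. Positive ions with $Z-N\gg\sqrt Z$ are not treated.

Section 2 analyzes $I$. Sections 3 and 4 deduce Theorems \ref{t1} and \ref{t2} from Theorem \ref{t3}, which is proved in Section 5. Two appendices contain the a priori estimates and the value of $\kappa$.

\section{Analysis of the second-order limit theory}
We use three standard facts. First, $\|\cdot\|$ is a norm on signed measures of finite energy [CF09, Appendix], and Dirichlet's principle gives
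\begin{equation}\label{dir}
 \Bigl|\int f\,d\nu\Bigr|\le C\|f\|_{C^1(\Sigma)}\|\nu\| .
\end{equation}
Second, on $\Sp^m$ every $f$ equals $U^{\tilde f\sigma}$, where $\tilde f=f+\frac2s\partial_ru$ and $u$ is the harmonic extension of $f$ to the ball. Schauder estimates and rotation invariance give
\begin{equation}\label{inv}
 \|\tilde f\|_{C^k}\le C\|f\|_{C^{k+2}},\qquad \|U^{f\sigma}\|_{C^k(\Sp^m)}\le C\|f\|_{C^k}.
\end{equation}
Third, let $\beta\ge0$ have finite energy and integer mass $j\ge1$, and let $y_1,\dots,y_j$ be independent with law $\beta/j$. Expanding $W$ gives
\begin{equation}\label{iid}
 {\mathbb E}\,W\Bigl(\gamma+\sum\delta_{y_i}\Bigr)=W(\gamma+\beta)-\frac{\|\beta\|^2}{2j}\le W(\gamma+\beta).
\end{equation}
So continuous charge of integer mass is allowed in trial states.

Let $\omega_\alpha$ be the smooth measure on $\Sigma$ whose potential is $1$ on $S_\alpha$ and $0$ on the other spheres. Then $C_{\alpha\beta}=\langle\omega_\alpha,\omega_\beta\rangle=\omega_\beta(S_\alpha)$ is the capacitance matrix. The equilibrium measure $\omega=\sum\omega_\alpha$ has positive density.

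\begin{proposition}\label{limit} Let $|t|\le t_0$ and let $Z$ be large. Then $I$ has a unique minimizer $\nu_t$ on $\cK_t=\{\nu\in\cK:\nu(\Sigma)=t\}$ and a unique minimizer $\nu_*=\nu_{t_*}$ on $\cK$. Moreover, for a suitable constant $C_0$:
\begin{itemize}
\item[a)] (stability) $I(\nu)\ge I(\nu_t)+\frac12\|\nu-\nu_t\|^2$ on $\cK_t$, and likewise for $\nu_*$ on $\cK$.
\item[b)] (bounds) $\|\nu_t\|\le C$ and $c\le t_*\le C$.
\item[c)] (regularity) If $Z_\alpha\ge C_0\sqrt Z$, the density of $\nu_t$ on $S_\alpha$ has $C^3$ norm at most $C$.
\item[d)] (explicit solution) If $Z_\alpha\ge C_0\sqrt Z$ for all $\alpha$, then
\begin{gather*}
 t_*=\sum_{\alpha,\beta}C_{\alpha\beta}\chi_\beta,\qquad
 \nu_t=\sum_\alpha\Bigl(\chi_\alpha+\frac{t-t_*}{\omega(\Sigma)}\Bigr)\omega_\alpha,\\
 I(\nu_t)=-\frac12\sum_{\alpha,\beta}C_{\alpha\beta}\chi_\alpha\chi_\beta+\frac{(t-t_*)^2}{2\omega(\Sigma)} .
\end{gather*}
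For $M=1$ this gives $t_*=\kappa$.
\end{itemize}
\end{proposition}
\pf{Proof} By (\ref{dir}), $I(\nu)\ge\frac12\|\nu\|^2-C\|\nu\|$. If $Z_\alpha$ is the largest charge, then $t\sigma_\alpha\in\cK_t$ and $I(t\sigma_\alpha)\le C$. So minimizing sequences are bounded in norm and in mass. Existence follows from weak* compactness and lower semicontinuity of the energy of positive measures. As $I$ is quadratic on a convex set, the variational inequality gives a) and uniqueness. The upper bounds in b) follow as well. Varying $\nu_*$ in the direction $\omega$ gives $t_*=\langle\nu_*,\omega\rangle\ge\sum\chi_\alpha\omega(S_\alpha)\ge c$.

For c), fix $\nu_t$ off $S_\alpha$ and fix its mass on $S_\alpha$. Without the lower constraint, the minimizer is the measure that makes the total potential constant on $S_\alpha$. By (\ref{dir}) and (\ref{inv}) its density is bounded in $C^3$. It therefore satisfies the constraint if $C_0$ is large, and so it equals $\nu_t|_{S_\alpha}$.

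For d), put $\bar\nu=\sum\chi_\alpha\omega_\alpha$. Then $I(\nu)=\frac12\|\nu-\bar\nu\|^2-\frac12\|\bar\nu\|^2$, and $\omega/\omega(\Sigma)$ has least norm among measures of mass one. So the stated measure is the minimizer without the lower constraint. It has bounded density, hence is admissible. \hfill$\Box$

\section{Charge transfer and equidistribution}
The following a priori estimate is proved in Appendix A.

\begin{proposition}\label{apriori} Let $\Sigma\subset\R^{m+1}$ be a finite union of disjoint spheres. Let $\rho\ge0$ be a measure on $\Sigma$ of mass $Z$ and density at most $\Gamma Z$. Let $X=\{x_1,\dots,x_N\}\subset\Sigma$ have counting measure $\mu$, with $N\ge Z-t_0Z^{s/m}$, and put $\Phi=U^{\mu-\rho}$. Suppose that each $x_i$ minimizes $\Phi_i=\Phi-K(\cdot-x_i)$ over $\R^{m+1}$. Then for large $Z$, with constants depending only on $\Sigma,\Gamma,t_0$,
\[
 |x_i-x_j|\ge cZ^{-1/m}\quad(i\ne j),\qquad -CZ^{s/m}\le\Phi\le CZ^{s/m}+\dist(\cdot,X)^{-s}.
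\]
\end{proposition}

Now let $m=2$, and let $\mu$ be a minimizer of $V_N$ with $N\ge Z-t_0\sqrt Z$. By Newton's theorem, $x_i$ minimizes $\Phi_i$ outside the cores. Since $\Phi_i$ is harmonic inside them, the proposition applies. It shows that $\Phi=O(\sqrt Z)$ in $L^1_{loc}$. Extend $f\in C^2(\Sigma)$ to $\R^3$ with compact support and use $-\Delta\Phi=4\pi(\mu-\rho)$. This gives
\begin{equation}\label{rough}
 \Bigl|\int f\,d(\mu-\rho)\Bigr|\le C\sqrt Z\,\|f\|_{C^2},\qquad\mbox{in particular }|N_\alpha-Z_\alpha|\le C\sqrt Z .
\end{equation}
Put $E_0=d^{-1}\sum F_0(\lfloor Z_\alpha\rfloor)$, with $F_0(0)=0$. For any configuration on $\Sigma$, Newton's theorem also gives
\begin{equation}\label{split}
 V_N+V^{nuc}-\sum E^{at}_\alpha=W(\mu-\rho)-E_0+O(1).
\end{equation}
Call $\alpha$ {\it heavy} if $Z_\alpha\ge Z^{3/5}$, and {\it light} otherwise. The largest nucleus is heavy.

\begin{lemma}\label{dress} Let $\nu$ be a signed measure on $\Sigma$ with $\|\nu\|\le C\sqrt Z$. For each heavy $\alpha$ assume that $\nu|_{S_\alpha}$ has a density of $C^3$ norm at most $C\sqrt Z$, and that $n_\alpha=Z_\alpha+\nu(S_\alpha)$ is an integer. Let $\mu_\alpha$ minimize $W(\gamma_\alpha)$, $\gamma_\alpha=\mu_\alpha-\rho_\alpha-\nu|_{S_\alpha}$, among $n_\alpha$-point configurations on $S_\alpha$. Then $\gamma=\sum_{\alpha\ {\rm heavy}}\gamma_\alpha$ satisfies
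\[
 \Bigl|\int f\,d\gamma\Bigr|\le C\|f\|_{C^3}Z^{1/2-2\delta},\qquad
 W(\gamma+\nu)=E_0+Z\,I(\nu/\sqrt Z)+O(Z^{1-2\delta}).
\]
\end{lemma}
\pf{Proof} Rescale $S_\alpha$ to the unit sphere, and write $n=n_\alpha$. Then $\gamma_\alpha=\mu_\alpha-n\sigma-\tau$ with $\|\tau\|_{C^3}\le C\sqrt Z$. So Theorem \ref{t3}b applies with $A=C\sqrt{Z/n}$. The first claim follows, since
\[
 \sqrt n\min\{1,A^3n^{-1/10}\}\le C\sqrt Z\min\{A^{-1},A^{11/5}Z^{-1/10}\}\le CZ^{1/2-1/32}.
\]
The function $u\mapsto F_{u\tau}(n)$ is Lipschitz on $[0,1]$. Its derivative is almost everywhere $-\int U^\tau d(\mu^u-n\sigma-u\tau)$, where $\mu^u$ is a minimizer for $u\tau$. By the same estimate this is $O(Z^{1-2\delta})$. Together with Theorem \ref{t3}c we get
\[
 d\cdot W(\gamma_\alpha)=F_\tau(n)=F_0(\lfloor Z_\alpha\rfloor)-\kappa\sqrt{Z_\alpha}\,\nu(S_\alpha)+O(Z^{1-2\delta}).
\]
For light $\alpha$, the first two terms on the right are $O(Z^{9/10})$. Finally, on a heavy sphere $S_\alpha$ the potentials $U^\nu$ and $U^{\gamma_\beta}$, $\beta\ne\alpha$, have $C^3$ norm $O(\sqrt Z)$. So all cross terms $\langle\gamma_\alpha,\nu\rangle$ and $\langle\gamma_\alpha,\gamma_\beta\rangle$ in $W(\gamma+\nu)$ are $O(Z^{1-2\delta})$. \hfill$\Box$

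\pf{Proof of Theorem \ref{t1}} By (\ref{rough}), the potential $Q_\alpha$ of $\sum_{\beta\ne\alpha}(\mu_\beta-\rho_\beta)$ has norm $O(\sqrt Z)$ in $C^5(S_\alpha)$. By (\ref{inv}), $Q_\alpha=\mbox{const}-U^{\tau_\alpha}$ on $S_\alpha$, where $\tau_\alpha$ has mean zero and $C^3$ norm $O(\sqrt Z)$. Freezing the electrons on the other spheres shows that $\mu_\alpha$ minimizes $W(\mu_\alpha-N_\alpha\sigma_\alpha-\tau_\alpha)$. Theorem \ref{t3}a with $A=C\sqrt{Z/N_\alpha}$, together with (\ref{rough}), proves b).

{\it Upper bound.} Let $\nu=\sqrt Z\nu_t+\sum b_\alpha\sigma_\alpha$. Here $\sum b_\alpha=0$, all $b_\alpha$ except that of the largest nucleus lie in $[0,1)$, and all $Z_\alpha+\nu(S_\alpha)$ are integers. On heavy spheres use the configurations of Lemma \ref{dress}, which applies by Proposition \ref{limit}. On light spheres sample from $\rho+\nu\geq0$ as in (\ref{iid}). By (\ref{split}),
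\begin{equation}\label{upper}
 E(N)+V^{nuc}-\sum E^{at}_\alpha\le Z\,I(\nu_t)+CZ^{1-2\delta}.
\end{equation}
This holds whether or not $E(N)$ is attained.

{\it Lower bound.} We construct a measure $\nu$ from the minimizer $\mu$. On a heavy sphere put $\nu=\tau_\alpha+(N_\alpha-Z_\alpha)\sigma_\alpha$. Then $\mu_\alpha$ is a minimizer as in Lemma \ref{dress}.

Let $\beta$ be light, so that $N_\beta\le CZ^{3/5}$, and rescale $S_\beta$ to the unit sphere. Comparison with $N_\beta$ independent uniform points, using (\ref{rough}) for the term with $Q_\beta$, gives $W(\mu_\beta)\le\frac12N_\beta^2+CZ$. Hence $W(\mu_\beta)\le CZ^{6/5}$ and $W(\mu_\beta-\rho_\beta)\le CZ$. Let $\tilde\mu_\beta$ be the convolution of $\mu_\beta$ with the Poisson kernel of parameter $r=1-Z^{-3/10}$, and put $\nu=\tilde\mu_\beta-\rho_\beta$ on $S_\beta$. Two smoothed charges interact through
\[
 |r^2x-y|^{-1}=\bigl((1-r^2)^2+r^2|x-y|^2\bigr)^{-1/2}.
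\]
So $\frac12\|\tilde\mu_\beta\|^2\le r^{-1}W(\mu_\beta)+N_\beta/(1-r^2)$. It follows that
\[
 \tfrac12\|\tilde\mu_\beta-\rho_\beta\|^2\le W(\mu_\beta-\rho_\beta)+CZ^{9/10}\le CZ .
\]
Also $|\int f\,d(\mu_\beta-\tilde\mu_\beta)|\le CZ^{3/10}\|f\|_{C^2}$. Thus the smoothing changes the interactions between different spheres by $O(Z^{4/5})$.

We now have $\nu/\sqrt Z\in\cK_t$ and
\begin{equation}\label{decomp}
 \mu-\rho=\gamma+\nu+\sum_{\beta\ {\rm light}}(\mu_\beta-\tilde\mu_\beta).
\end{equation}
Lemma \ref{dress} and Proposition \ref{limit}a give
\[
 W(\mu-\rho)-E_0\ge Z\,I(\nu_t)+\tfrac12\|\nu-\sqrt Z\nu_t\|^2-CZ^{1-2\delta}.
\]
With (\ref{split}) and (\ref{upper}) this proves c), and also $\|\nu-\sqrt Z\nu_t\|\le CZ^{1/2-\delta}$. Now a) follows from (\ref{decomp}), (\ref{dir}) and Lemma \ref{dress}. \hfill$\Box$

\section{The largest negative ion}
\pf{Proof of Theorem \ref{t2}} We know that $N_*\ge\lfloor Z\rfloor$, and (\ref{rough}) gives $N_*\le Z+C\sqrt Z$. Sending one electron to infinity shows $E(N)\le E(N-1)$. If $E(N)$ is not attained, an electron escapes along a minimizing sequence, and so $E(N)=E(N-1)$. Therefore $E(N_*)=\min_NE(N)$.

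Write $N_*=Z+t\sqrt Z$ and $\lfloor Z+t_*\sqrt Z\rfloor=Z+t_1\sqrt Z$. Adding $(t_1-t_*)\sigma_\alpha$ to $\nu_*$ on a heavy sphere shows $I(\nu_{t_1})\le I(\nu_*)+CZ^{-1/2}$. Apply Theorem \ref{t1}c at $t$ and (\ref{upper}) at $t_1$. This gives $I(\nu_t)\le I(\nu_*)+CZ^{-2\delta}$. By (\ref{dir}) and Proposition \ref{limit}a, $|t-t_*|\le C\|\nu_t-\nu_*\|\le CZ^{-\delta}$. The assertions about $t_*$ are in Proposition \ref{limit}. \hfill$\Box$

\section{The chemical potential of a single sphere}
Here we prove Theorem \ref{t3}. Part a) is trivial if $A>c_1n^{1/m}$, so assume $A\le c_1n^{1/m}$. We take $c_1$ so small that $n$ is large and $|\tau|\le n/8$. The function $\tau$ stays fixed. Everything below holds, with the same constants, for all particle numbers in $[n/2,2n]$.

\subsection{Cells and patches}
Dilate $\Sp^m$ to the sphere $S$ of radius $R\sim n^{1/m}$ whose surface measure $H$ has mass $n$. This multiplies energies and potentials by $R^{-s}$. Let $X$ be a minimizer, with counting measure $\mu$, and put
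\[
 \nu=\mu-H,\qquad Q=-U^\tau,\qquad \Phi=U^\nu+Q,\qquad G(\gamma)=W(\gamma)+\int Q\,d\gamma .
\]
Both $Q$ and $\Phi$ have mean zero on $S$, and $|\nabla^jQ|\le CAR^{-j}$ on $S$ for $j\le3$. Let $G_{n'}$ be the minimum of $G(\mu'-\frac{n'}nH)$ over $n'$-point configurations on $S$. Up to a constant independent of $n'$ it equals $R^{-s}F_\tau(n')$, and $G_n=G(\nu)$.

Each $x_i$ minimizes $\Phi_i=\Phi-K(\cdot-x_i)$ on $S$, and the mean of $\Phi_i$ on $S$ is negative. By the minimum principle, $x_i$ minimizes $\Phi_i$ on $\R^{m+1}$. So Proposition \ref{apriori} gives, for some $c_0\le1$,
\begin{equation}\label{micro}
 |x_i-x_j|\ge c_0,\qquad -C\le\Phi\le C+\dist(\cdot,X)^{-s}.
\end{equation}
Let $D(n)$ be the larger of $A$ and the supremum of $d_\infty(\mu,H)$ over all minimizers. Fix any
\begin{equation}\label{defD}
 D\ge\max\{D(n'):|n'-n|\le\sqrt n\}.
\end{equation}
Then $\nu$ is a sum of {\it cells} $\nu_i=\delta_{x_i}-\beta_i$. Here $\beta_i$ is a probability measure supported within distance $D$ of $x_i$, and $\sum\beta_i=H$.

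More generally, a {\it cluster} on $S$ or in $\R^m$ is a finite sum of cells such that the points are $c$-separated, the supports lie within distance $CD$ of the points, and the background $\sum\beta_i$ has density at most $C$.

\begin{lemma}\label{dipole} Let $\nu_i,\nu_j$ be cells of a cluster, possibly equal. Suppose $|J(x,y)|\le\Theta|x-y|^{-s}$ and $|\nabla_x\nabla_yJ(x,y)|\le\Theta|x-y|^{-m-1}$ for $x,y$ within distance $CD$ of $x_i,x_j$ respectively. Then
\[
 \Bigl|\iint_{x\ne y}J\,d\nu_i\,d\nu_j\Bigr|\le C\Theta\,D^{m+1}(D+|x_i-x_j|)^{-m-1}.
\]
\end{lemma}
\pf{Proof} If $|x_i-x_j|\le C'D$, the left side is at most $C\Theta$, by separation and because $U^{\beta_i}\le C$. Otherwise it is the average of the double difference $J(x_i,x_j)-J(x,x_j)-J(x_i,y)+J(x,y)$ against $\beta_i\otimes\beta_j$. This is at most $C\Theta D^2|x_i-x_j|^{-m-1}$. \hfill$\Box$

\medskip
By separation, the sum of these bounds over all $j$ with $|x_i-x_j|\ge r$ is at most $C\Theta D^{m+1}/(D+r)$. In particular, each cell interacts with its whole cluster by $O(D^m)$, and
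\[
 e(X):=W(\nu)/n=O(D^m).
\]

Let $\Lambda=\Lambda_p$ be the volume preserving azimuthal chart at $p\in S$. It maps rays from $0\in\R^m$ to meridians, and balls $B_\ell$ to caps of the same volume. It has the form $R\Lambda^1(\cdot/R)$, where $\Lambda^1$ is smooth away from the antipode and $\nabla\Lambda^1(0)$ is an isometry. Let $\bar\Phi_\ell(p)$ be the mean of $\Phi$ over $\Lambda_p(B_\ell)$. By (\ref{micro}), $|\bar\Phi_\ell|\le C$ for $\ell\ge1$.

In the rest of this subsection and in the next, $C_2D\le\ell\le4\sqrt R$ with $C_2$ large. Put
\[
 b=|B_\ell|,\qquad \cR=D^{m+1}\ell^{m-1}\log\ell .
\]
Lemma \ref{dipole} has three consequences.
\begin{itemize}
\item[(i)] Split a cluster along the boundary of a cap of radius at most $4\ell$. Then the two parts interact by $O(\cR)$. Indeed, there are $O(\ell^{m-1})$ inner points at distance between $j$ and $j+1$ from the boundary, and each contributes $O(D^{m+1}/(D+j))$.
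\item[(ii)] Deleting $O(D\ell^{m-1})$ cells changes $G$ by $O(\cR)$.
\item[(iii)] A cluster $P$ in $B_{4\ell}\subset\R^m$ satisfies $G(\Lambda_\#P)=W(P)+O(\cR)$. Indeed, the kernel $K(\Lambda x-\Lambda y)-K(x-y)$ has $\Theta\le C\ell/R\le C/\ell$, and each cell contributes $O(DA/R)$ to the term with $Q$.
\end{itemize}
An {\it $\ell$-patch} is a cluster supported in $\bar B_\ell\subset\R^m$, with separation at least $c_0/2$, cell radius at most $2D$ and background density at most $1$. Let $w(\ell)$ be the infimum of $W$ over all $\ell$-patches. The cells of $\nu$ with $x_i\in\Lambda_p(B_{\ell-2D})$, pulled back by $\Lambda_p$, form an $\ell$-patch $P_p$.

\subsection{Inserting and removing particles}
\step{1}{A map which opens a hole}
Fix $p$ and let $B=\Lambda_p(B_\ell)$. For $x\in S$, let $u(x)\in[0,n]$ be the volume of the cap centred at $p$ whose boundary contains $x$. Put
\[
 g(u)=\min\Bigl\{u,\ \frac{b(n-u)}{n-b}\Bigr\},\qquad q(x)=\min\{1,b/u(x)\}.
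\]
For $|t|\le\frac12$, let $\Psi_t:S\to S$ move points along meridians so that $u$ becomes $u+tg(u)$. Its Jacobian is $1+t$ on $B$ and $1-tb/(n-b)$ off $B$. On $B$ it is a dilation in the chart $\Lambda_p$.

The maps $\Psi_t$ are piecewise smooth and uniformly bi-Lipschitz, and
\begin{equation}\label{psi}
 |\partial_t^j\Psi_t|\le CRq^j,\qquad |\nabla\partial_t^j\Psi_t|\le Cq^j\qquad(j=1,2).
\end{equation}
To see this on $\{u\le n/2\}$, use the chart $\Lambda_p$. There the map is $y\mapsto(1+t\varphi(u))^{1/m}y$ with $\varphi=g/u$, and $0\le\varphi\le q$, $u|\varphi'|\le2q$. On $\{u\ge n/2\}$ use $\Lambda_{-p}$. There the map is the dilation by $(1-tb/(n-b))^{1/m}$, and $q\sim b/n$. In both cases the chart satisfies $|\nabla^i\Lambda|\le CR^{1-i}$, and (\ref{psi}) follows.

Two points $x,y$ can be joined by a meridian arc and an arc on a parallel, of total length at most $C|x-y|$. Along this path $q\le\bar q:=\max\{q(x),q(y)\}$. Hence
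\begin{equation}\label{psi2}
 |\partial_t^j\Psi_t(x)-\partial_t^j\Psi_t(y)|\le C\bar q^{\,j}|x-y|\qquad(j=1,2).
\end{equation}

\step{2}{Energy of the transported configuration}
We transport both points and background, and claim that $f(t)=G((\Psi_t)_\#\nu)$ satisfies
\begin{equation}\label{taylor}
 f(t)=G_n+\frac{tbn}{n-b}\,\bar\Phi_\ell(p)+O(D^mbt^2).
\end{equation}
Put $z=\Psi_tx-\Psi_ty$. The second derivative of the kernel is
\[
 \partial_t^2K(z)=\nabla^2K(z)[\dot z,\dot z]+\nabla K(z)\cdot\ddot z .
\]
Its mixed derivative in $x$ and $y$ involves only first spatial derivatives of $\Psi_t,\dot\Psi_t,\ddot\Psi_t$. As $\ell\geq C_2D$, the weight $q$ varies by a bounded factor on each cell. So by (\ref{psi}) and (\ref{psi2}), Lemma \ref{dipole} applies with $\Theta=C(q(x_i)^2+q(x_j)^2)$. Also $|\nabla\partial_t^2(Q\circ\Psi_t)|\le CAq^2/R$. Since $\sum q(x_i)^2\le C\int q^2dH\le Cb$, we get $|f''|\le CD^mb$.

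For the first derivative put $\mu_t=(\Psi_t)_\#\mu$ and $\xi_t=(\Psi_t)_\#H-H$. Then
\[
 f(t)=G(\mu_t-H)-\int(U^{\mu_t-H}+Q)\,d\xi_t+\tfrac12\|\xi_t\|^2 .
\]
The first term is smooth in $t$ and minimal at $t=0$. The density of $\xi_t/t$ is bounded and tends to $-g'(u)$ almost everywhere, while $U^{\mu_t}\to U^\mu$ in $L^1(H)$. So $f'(0)=\int\Phi\,g'(u)\,dH$. As $\Phi$ has mean zero, this equals $\frac n{n-b}\int_B\Phi\,dH$, which proves (\ref{taylor}).

\step{3}{Refilling the hole}
Let $k$ be an integer with $|k|\le b/4$, and $n'=n+k$. Define $\varepsilon$ and $\ell'$ by
\[
 \varepsilon b=k(n-b)/n',\qquad |B_{\ell'}|=b+k,
\]
and write $\Psi=\Psi_\varepsilon$. With this choice, $\Psi_\#H=\frac{n'}nH$ outside $\Psi(B)$, and the cap $\Psi(B)$ has volume $(b+k)n/n'$.

Let $\nu_{out}$ consist of the cells with $x_i\notin\Lambda(B_{\ell+2D})$. In the chart, $\Psi$ dilates $P_p$ by $(1+\varepsilon)^{1/m}$. So (i)--(iii) give
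\begin{equation}\label{cut}
 f(\varepsilon)=G(\Psi_\#\nu_{out})+(1+\varepsilon)^{-s/m}W(P_p)+O(\cR).
\end{equation}
Take any $\ell'$-patch $P'$. Dilate it by $(n/n')^{1/m}=1+O(1/\ell)$ and map it to $S$ by $\Lambda$. The result lies in the closed cap $\Psi(B)$. Together with $\Psi_\#\nu_{out}$ it forms a cluster $\gamma$ whose background is at most $\frac{n'}nH$. By (i) and (iii),
\begin{equation}\label{paste}
 G(\gamma)=G(\Psi_\#\nu_{out})+W(P')+O(\cR).
\end{equation}
The unused part of $\frac{n'}nH$ is a nonnegative measure of integer mass. Neutralize it by independent random points. This produces $n'$ points in total, and (\ref{iid}) gives $G_{n'}\le G(\gamma)$. Combining (\ref{taylor}), (\ref{cut}) and (\ref{paste}), and using $|\bar\Phi_\ell|\le C$, we obtain
\begin{equation}\label{surgery}
 G_{n+k}-G_n\le w(\ell')-(1+\varepsilon)^{-s/m}W(P_p)+k\bar\Phi_\ell(p)+C\cR+CD^mk^2/b .
\end{equation}

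\step{4}{Equidistribution of energy}
The case $k=0$ gives $w(\ell)\le W(P_p)\le w(\ell)+C\cR$ for every $p$. By (i) and (iii), $W(P_p)$ equals, up to $O(\cR)$, the sum of $\frac12\iint_{x\ne y}K\,d\nu_i\,d\nu$ over the cells in $P_p$. For uniformly random $p$, each cell belongs to $P_p$ with probability $|B_{\ell-2D}|/n$. Averaging over $p$ therefore gives $w(\ell)=e(X)b+O(\cR)$. Hence
\begin{equation}\label{equi}
 w(\ell)=e(X)b+O(\cR),\qquad W(P_p)=e(X)b+O(\cR)\quad\mbox{for all }p.
\end{equation}
The number $w(\ell)$ does not depend on the sphere. So if $X'$ is a minimizer for another particle number, to which the above applies with the same $D$ and $\ell$, then
\begin{equation}\label{compare}
 |e(X)-e(X')|\le C\cR/b .
\end{equation}

\step{5}{The potential is nearly constant}
Now let $2C_2D\le\ell\le\sqrt R$ and $|k|\le k_0:=\lceil b\ell^{-1/2}\rceil$. Then $k_0\le\sqrt n$ and $D^mk^2/b\le C\cR$. Since $b^2\le Cn$,
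\[
 b+k-(1+\varepsilon)^{-s/m}b=\vartheta k+O(k^2/b+1).
\]
Inserting (\ref{equi}), for $\ell$ and $\ell'$, into (\ref{surgery}) yields
\begin{equation}\label{oneside}
 G_{n+k}-G_n\le k\bigl(\vartheta e(X)+\bar\Phi_\ell(p)\bigr)+C\cR\qquad\mbox{for all }p.
\end{equation}
Averaging over $p$ removes $\bar\Phi_\ell$. Apply this averaged inequality also to a minimizer $X'$ with $n+k$ points, with $-k$ in place of $k$. This is allowed by (\ref{defD}). The change of units is a factor $1+O(|k|/n)$, and (\ref{compare}) lets us replace $e(X')$ by $e(X)$. We get the reverse inequality, and so
\begin{equation}\label{twoside}
 G_{n+k}-G_n=k\vartheta e(X)+O(\cR).
\end{equation}
Subtracting this from (\ref{oneside}) gives $k\bar\Phi_\ell(p)\ge-C\cR$. Taking $k=\pm k_0$, we conclude that
\begin{equation}\label{key}
 \sup_S|\bar\Phi_\ell|\le C\min\{1,\,D^{m+1}\ell^{-1/2}\log\ell\}\qquad(2\le\ell\le\sqrt R).
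\end{equation}
For $\ell<2C_2D$ this is just the bound $|\bar\Phi_\ell|\le C$.

\subsection{From the potential to the transport distance}
Off $S$ we have $\Phi(x)=\int\cP(x,y)\Phi(y)\,dH(y)$, with the Poisson kernel
\[
 \cP(x,y)=\frac{\bigl|R^2-|x|^2\bigr|}{|\Sp^m|\,R\,|x-y|^{m+1}} .
\]
Let $h=\dist(x,S)\in[C,R/2]$ and $\ell=\sqrt h$. By (\ref{micro}), $\int\cP|\Phi|\,dH\le\Phi(x)+C\le C$. Averaging over caps of radius $\ell$ is a symmetric operator, and it changes $\cP(x,\cdot)$ by at most $C(\ell/h)\cP(x,\cdot)$. Hence $|\Phi(x)|\le\sup|\bar\Phi_\ell|+C\ell/h$. By (\ref{key}), (\ref{micro}), the maximum principle and the gradient estimate for harmonic functions,
\begin{equation}\label{grad}
 |\nabla\Phi(x)|\le\frac Ch\min\{1,D^{m+1}h^{-1/5}\}\qquad(2\le h\le R).
\end{equation}

Let $\phi$ be a smooth radial mollifier on $\R^{m+1}$ of radius $r_0$, a large constant. Let $\pi$ be the radial projection onto $S$, and $\hat\mu=\pi_\#(\mu*\phi)$. Then $d_\infty(\mu,\hat\mu)\le2r_0$, and $\pi_\#(H*\phi)=H$ by symmetry. By (\ref{micro}), $|\nabla^j(\Phi*\phi)|\le Cr_0^{-j}$ for $j=1,2$. So $(\nu-\tau)*\phi$ has density $O(r_0^{-2})$ in a shell of thickness $2r_0$, and its projection has density $O(1/r_0)$. The density of $\tau$ with respect to $H$ is at most $\frac14$ in absolute value. We can thus fix $r_0$ so that $\hat\mu$ has density at least $\frac12$.

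Put $\tilde U=U^\nu*\phi$ and $\psi(y)=\int_0^\infty\tilde U(ty)\,t^{m-2}dt$ for $y\in S$. Integrate the equation $-\Delta\tilde U=s|\Sp^m|\,\nu*\phi$ along rays with weight $t^m$. The radial part of $\Delta$ integrates to zero because $\nu$ is neutral. We find
\[
 \frac{d\hat\mu}{dH}-1=-\operatorname{div}_SY,\qquad Y=\frac R{s|\Sp^m|}\nabla_S\psi,
\]
and
\[
 |Y|\le C\int_0^\infty\Bigl(\frac rR\Bigr)^{m-1}\sup_{|x|=r}|\nabla\tilde U|\,dr .
\]
For $|r-R|\le2r_0$ we have $|\nabla\tilde U|\le C$. Elsewhere $\tilde U=\Phi-Q$. For $r\le2R$ use (\ref{grad}) and $|\nabla Q|\le CA/R$. For $r\ge2R$, neutrality and $|U^\nu|\le CA$ on $\{r=3R/2\}$ give $|\nabla\tilde U|\le CAR^mr^{-m-1}$. Altogether,
\[
 |Y|\le CA+C\int_1^\infty\min\{1,D^{m+1}h^{-1/5}\}\,\frac{dh}h\le C(A+\log D).
\]
The densities $\varrho_t=1-t+t\,d\hat\mu/dH\ge\frac12$, $0\le t\le1$, solve the continuity equation with velocity $Y/\varrho_t$. The flow carries $H$ to $\hat\mu$ and moves no point by more than $2\sup|Y|$. Taking equality in (\ref{defD}), we have proved
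\begin{equation}\label{boot}
 D(n)\le C(A+\log D)\le C'A+\tfrac12\max\{D(n'):|n'-n|\le\sqrt n\}.
\end{equation}

\subsection{Proof of Theorem \ref{t3}}
a) Put $D_j=\max\{D(n'):|n'-n|\le2j\sqrt n\}$ for $0\le j\le\sqrt n/8$. By (\ref{boot}), $D_j\le C'A+\frac12D_{j+1}$. Trivially $D_j\le Cn^{1/m}$. Iterating gives $D(n)=D_0\le CA$, which is a). From now on we take $D=CA$.

\medskip\noindent
b) On the unit sphere, $\int f\,d(\mu-n\sigma-\tau)=\int\tilde f\,\Phi\,d\sigma$, with $\|\tilde f\|_{C^1}\le C\|f\|_{C^3}$ by (\ref{inv}). In the units of $S$, the mean of $|\Phi|$ is bounded, by (\ref{micro}). Averaging $\tilde f$ over caps of radius $\ell=\sqrt R$ changes it by $O(\|\tilde f\|_{C^1}\ell/R)$. Moving the average onto $\Phi$ and using (\ref{key}), the integral is at most $C\|f\|_{C^3}R^s\min\{1,A^{m+1}R^{-1/5}\}$. This is b).

\medskip\noindent
c) Let $\tau=0$, $A=1$ and $\ell=\sqrt R$, so that $D$ is a constant. By (\ref{compare}), applied to all $n'\geq n$, the numbers $e(X)$ converge to a limit $e$ as $n\to\infty$, and $e(X)=e+O(R^{-1/2}\log R)$. Put $e_m=e\,|\Sp^m|^{-s/m}$. Since $F_0(n)=R^sn\,e(X)$, the first assertion follows. By (\ref{twoside}), for $0\le k\le k_0$,
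\[
 F_0(n+k)-F_0(n)=e_m\bigl((n+k)^\vartheta-n^\vartheta\bigr)+O(k_0n^{s/m-\eta}).
\]
We can go from $n$ to $n'$ in at most $1+C(n'-n)/k_0$ such steps. As $k_0\le\sqrt n$, adding them proves the second assertion. \hfill$\Box$

\section*{Appendix A: Separation and the size of the potential}
We prove Proposition \ref{apriori}. Put $a=Z^{-1/m}$ and $\lambda_i=\Phi_i(x_i)$. By Newton's theorem, the mean of $\Phi_i-\lambda_i\ge0$ over $\partial B(x_i,r)$ is
\[
 \int\bigl(K(y-x_i)-r^{-s}\bigr)_+\,d\rho(y)-\sum_{j\ne i}\bigl(K(x_j-x_i)-r^{-s}\bigr)_+ .
\]
The integral is at most $CZr$. Choosing $r=2|x_i-x_j|$ gives $r^{-s}\le CZr$, that is, $|x_i-x_j|\ge ca$.

Now fix $r=ca/4$. In $B(x_i,4r)$ the function $\Phi_i-\lambda_i$ is nonnegative and subharmonic. Its mean over $B(x_i,2r)$ is at most $CZr\le Ca^{-s}$. So $\Phi_i\le\lambda_i+Ca^{-s}$ on $\partial B(x_i,r)$.

Let $\lambda=\max\lambda_i$. Then $\Phi\ge\lambda$, and $\lambda\le0$ because each $\Phi_i$ vanishes at infinity. Put
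\[
 U_r=\sum_i\min\{K(\cdot-x_i),r^{-s}\},\qquad \Phi^r=U_r-U^\rho .
\]
The function $\Phi^r$ is continuous, vanishes at infinity, and is subharmonic off the spheres $\partial B(x_i,r)$. On these spheres it is at most $\lambda':=\lambda+Ca^{-s}$. So $\Phi^r\le Ca^{-s}$ everywhere, which gives the upper bound for $\Phi$.

For the lower bound we may assume $\lambda'<0$. By separation, $U_r\le C_1Z$. Put $\theta=|\lambda'|/(C_1Z)$. Then $\Phi^r+\theta U_r\le0$ on the same spheres, and hence everywhere. Its behaviour at infinity gives $(1+\theta)N\le Z$. Thus $|\lambda'|\le C_1Z(Z-N)/N\le CZ^{s/m}$, and $\Phi\ge\lambda\ge-CZ^{s/m}$. \hfill$\Box$

\section*{Appendix B: The value of $\kappa$}
Let $m=2$ and $\tau=0$, and let $\triangle$ be the triangular lattice of density one. Since $\kappa=-\frac32e/\sqrt{4\pi}$, formula (\ref{kappa}) says that $e=\frac12\zeta_\triangle(1)=-1.9605\dots$. Letting $n\to\infty$ in (\ref{equi}) gives $w(\ell)=eb+O(\ell\log\ell)$.

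Split $1/r=f_T+g_T$ with $f_T(r)=\operatorname{erfc}(r/T)/r$ and $T\geq1$. Then $g_T(0)\le C/T$ and $|\nabla^2g_T|\le C(T+r)^{-3}$. As in Lemma \ref{dipole}, $g_T$ contributes $O(1/T)$ per cell to the energy of a patch. So if an $\ell$-patch $P$ has points $y_i$ and background density $1$ on $B_{\ell-C}$, then
\[
 W(P)=\frac12\sum_{i\ne j}f_T(|y_i-y_j|)-\frac b2\int_{\R^2}f_T+O(b/T)+O_T(\ell).\tag{B}
\]
Ewald's formula shows that $\sum_{a\in\triangle\setminus0}f_T(|a|)-\int_{\R^2}f_T\to\zeta_\triangle(1)$ as $T\to\infty$. Apply (B) to the patch formed by the Voronoi cells of $\triangle$ contained in $B_\ell$. Letting $\ell\to\infty$ and then $T\to\infty$ gives $e\le\frac12\zeta_\triangle(1)$. In particular $\kappa>0$.

For the converse we use [Op26a, Theorem 1.1]. It states the following. Let $f\geq0$ be a completely monotone function of $r^2$, and let ${\cal Y}\subset\R^2$ be locally finite with $\#({\cal Y}\cap B_\ell)/|B_\ell|\to1$. Then
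\[
 \liminf_{\ell\to\infty}\frac1{\#({\cal Y}\cap B_\ell)}\sum_{y\ne y'\in{\cal Y}\cap B_\ell}f(|y-y'|)\ \ge\sum_{a\in\triangle\setminus0}f(|a|).
\]
This applies to $f_T(r)=\frac2{\sqrt\pi}\int_{1/T}^\infty e^{-v^2r^2}dv$. Let ${\cal Y}$ be a local limit of $\Lambda_p^{-1}(X)$ along a subsequence $n\to\infty$. It is separated, and it has density one by Theorem \ref{t3}a. Apply (B) and (\ref{equi}) to $P_p$, and let $n\to\infty$, then $\ell\to\infty$, then $T\to\infty$. This gives $e\ge\frac12\zeta_\triangle(1)$. \hfill$\Box$

\section*{References}
\setlength{\parindent}{0pt}\setlength{\parskip}{2mm}

[BGHM26] C. Beltr\'an, C. Giannitsi, D. P. Hardin, R. W. Matzke, Asymptotics for Riesz and logarithmic energy on compact submanifolds, arXiv:2612.00172, 2026

[CF09] S. Capet, G. Friesecke, Minimum energy configurations of classical charges: Large $N$ asymptotics, arXiv:0907.5097, 2009

[Da78] B. E. J. Dahlberg, On the distribution of Fekete points, Duke Math. J. 45, 1978

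[Go00] M. G\"otz, On the distribution of weighted extremal points on a surface in $\R^d$, $d\ge3$, Potential Anal. 13, 2000

[KM98] J. Korevaar, M. A. Monterie, Approximation of the equilibrium distribution by distributions of equal point charges with minimal energy, Trans. Amer. Math. Soc. 350, 1998

[Ko96] J. Korevaar, Fekete extreme points and related problems, in: Approximation theory and function series, Bolyai Soc. Math. Stud. 5, 1996

[KS98] A. B. J. Kuijlaars, E. B. Saff, Asymptotics for minimal discrete energy on the sphere, Trans. Amer. Math. Soc. 350, 1998

[LS18] T. Lebl\'e, S. Serfaty, Fluctuations of two dimensional Coulomb gases, Geom. Funct. Anal. 28, 2018

[MHK00] R. Messina, C. Holm, K. Kremer, Ground state of two unlike charged colloids: An analogy with ionic bonding, Europhys. Lett. 51, 461--467, 2000

[MM19] J. Marzo, A. Mas, Discrepancy of minimal Riesz energy points, arXiv:1907.04814, 2019

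[Mo65] J. Moser, On the volume elements on a manifold, Trans. Amer. Math. Soc. 120, 1965

[Op26a] OpenAI, Universal optimality of the triangular lattice, preprint, github.com/openai/math, September 2026

[Op26b] OpenAI, Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms, preprint, github.com/openai/math, September 2026

[PR18] M. Petrache, S. Rota Nodari, Equidistribution of jellium energy for Coulomb and Riesz interactions, Constr. Approx. 47, 2018

[PS17] M. Petrache, S. Serfaty, Next order asymptotics and renormalized energy for Riesz interactions, J. Inst. Math. Jussieu 16, 2017

[PS20] M. Petrache, S. Serfaty, Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn--Kumar conjecture, Proc. Amer. Math. Soc. 148, 2020

[PS25] L. Peilen, S. Serfaty, Local laws and fluctuations for super-Coulombic Riesz gases, arXiv:2511.18623, 2025

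[RS15] S. Rota Nodari, S. Serfaty, Renormalized energy equidistribution and local charge balance in 2D Coulomb systems, Int. Math. Res. Not., 2015

[Sh99] B. I. Shklovskii, Screening of a macroion by multivalent ions: Correlation-induced inversion of charge, Phys. Rev. E 60, 5802, 1999

[ST10] M. Sodin, B. Tsirelson, Uniformly spread measures and vector fields, J. Math. Sci. 165, 2010

\end{document}
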